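\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Backward uniqueness from discrete sets for parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the heat equation with a bounded potential in $\R^d\times(0,T]$. We prove that a bounded solution is zero if, at time $T$, it vanishes or decays faster than every Gaussian on a set $\Lambda$ with $\limsup_{|x|\to\infty}|x|\dist(x,\Lambda)<2\pi T$. The constant is optimal in every dimension, and the result holds for systems and in exterior domains. For bounded ancient solutions, gaps of size $c|x|^{-1/3}$ and decay of order $\exp(-C|x|^{4/3})$ are enough, and both exponents are optimal for complex potentials.

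The coefficients are only measurable, so solutions need not be analytic. We combine a Carleman estimate with Beurling's sampling theorem to show that the Gaussian decay rate obeys an ordinary differential inequality, for which the zeros supply a boundary condition. Together, these force the rate to be infinite.
\end{abstract}

\maketitle

\section{Introduction}

The present state of a diffusion determines its past. Several problems ask whether a discrete sample of the present state already does so:
\begin{itemize}
\item \emph{Determining nodes.} Foias and Temam \cite{FT} conjectured that states on the Navier--Stokes attractor are distinguished by their values at finitely many points. Friz and Robinson \cite{FR} proved this for finite-dimensional attractors made of analytic functions. For a reaction--diffusion system on $\R^d$, both properties may fail.
\item \emph{Approximation by Gaussians.} The translates of a Gaussian along a set $\Lambda$ span $L^2$ exactly when no nonzero $L^2$ solution of the heat equation vanishes on $\Lambda$ at the corresponding time. The problem of describing such sets goes back to Zalik \cite{Za}.
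\item \emph{Point sensors.} The heat equation with a bounded potential is observable from thick sets of positive measure \cite{WZ}. Observability from a lattice fails even without a potential, unless the solution has a sign \cite{WZZ}.
\end{itemize}

To treat these situations together, we write $P=\partial_t-\Delta$ and consider functions $u$ with values in $\R^m$ such that
\begin{equation}\label{eq:pot}
|Pu|\le M|u|,
\end{equation}
or, more generally,
\begin{equation}\label{eq:gen}
|Pu|\le b(x)\big(\langle x\rangle|u|+|\nabla u|\big),\qquad b\text{ bounded},\quad \lim_{|x|\to\infty}b(x)=0 .
\end{equation}
Our question is how small the gaps of a set $\Lambda\subset\R^d$ must be for $u(\cdot,T)|_\Lambda=0$ to imply $u\equiv0$.

The existing theory uses information on much larger sets. Escauriaza, Seregin and \v Sver\'ak \cite{ESS} proved backward uniqueness when $u(\cdot,T)$ vanishes outside a ball. Landis and Oleinik \cite{LO} had conjectured that sufficiently fast decay of $u(\cdot,T)$ is enough. Escauriaza, Kenig, Ponce and Vega \cite{EKPV06} proved this for decay faster than every Gaussian, and variable coefficients were treated in \cite{Ng,WuZ}. A zero of infinite order, or a zero set of positive measure, also forces $u(\cdot,T)$ to vanish \cite{EFV,BZ}. None of these results applies to a discrete set of simple zeros. For the free heat equation on the line, $u(\cdot,T)$ is entire, and counting its zeros gives density theorems \cite{Za,As}. With a bounded potential, $u(\cdot,T)$ need not even be $C^2$.

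Discrete sets are better understood for the Fourier transform \cite{RS,KNS,Ly} and for Schr\"odinger equations \cite{KR,JPR}, where zeros are prescribed on both sides of the transform or at two times. For parabolic equations with rough coefficients we know of no earlier condition on the gaps that implies uniqueness. We measure the gaps by
\[
\kappa(\Lambda)=\limsup_{|x|\to\infty}|x|\dist(x,\Lambda).
\]
Our first result is a Landis--Oleinik theorem on discrete sets, with the optimal constant.

\begin{theorem}\label{thm:main}
Let $d,m\ge1$ and $R_0\ge0$. Let $u$ satisfy \eqref{eq:gen} in $\{|x|>R_0\}\times(0,T]$, with $|u|\le C_\varepsilon e^{\varepsilon|x|^2}$ for every $\varepsilon>0$. Let $\Lambda\subset\{|x|>R_0\}$ be such that
\[
\kappa(\Lambda)<2\pi T\qquad\text{and}\qquad \sup_{\lambda\in\Lambda}e^{a|\lambda|^2}|u(\lambda,T)|<\infty\quad\text{for every }a>0 .
\]
Then $u\equiv0$.
\end{theorem}

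\begin{remark}\label{rem:sharp}
The conclusion fails for $\kappa(\Lambda)=2\pi T$, in every dimension and already for $Pu=0$. Indeed,
\[
u(x,t)=-\operatorname{Im}\Big[\Big(\frac{T-iT}{t-iT}\Big)^{d/2}e^{-|x|^2/4(t-iT)}\Big]
\]
is caloric and bounded for $t\ge0$, and $u(x,T)=e^{-|x|^2/8T}\sin(|x|^2/8T)$. Sufficiently fine finite nets of the spheres $|x|^2=8\pi Tn$ form a discrete set of zeros with $\kappa(\Lambda)=2\pi T$.
\end{remark}

In the whole space, the same condition gives stability.

\begin{theorem}\label{thm:stab}
Let $M\ge0$ and $\kappa(\Lambda)<2\pi T$. There are $C>0$ and $\theta\in(0,1)$ such that every bounded solution of \eqref{eq:pot} in $\R^d\times(0,T]$ satisfies
\[
\|u(\cdot,T)\|_{L^\infty(\R^d)}\le C\Big(\sup_{\lambda\in\Lambda}|u(\lambda,T)|\Big)^{\theta}\|u\|_{L^\infty(\R^d\times(0,T])}^{1-\theta}.
\]
\end{theorem}

Solutions on an attractor have an infinite past, and far fewer points are then needed.

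\begin{theorem}\label{thm:anc}
(i) There is $c_0=c_0(d,m)>0$ with the following property. Let $M>0$ and let $u$ be a bounded solution of \eqref{eq:pot} in $\R^d\times(-\infty,0]$. If
\[
\limsup_{|x|\to\infty}|x|^{1/3}\dist(x,\Lambda)<c_0M^{-2/3}
\qquad\text{and}\qquad
\sup_{\lambda\in\Lambda}e^{M^{2/3}|\lambda|^{4/3}/c_0}|u(\lambda,0)|<\infty,
\]
then $u\equiv0$.

(ii) For every $d\ge1$ there are $M>0$ and a nonzero smooth solution $u:\R^d\times\R\to\mathbb C$ of \eqref{eq:pot}, periodic in time, such that $|u|\le Ce^{-\frac34|x|^{4/3}}$ and $u(\cdot,0)$ vanishes on the spheres $\frac34|x|^{4/3}=\pi n$ for all large integers $n$.
\end{theorem}

\begin{remark}
The spheres in (ii) are about $\pi|x|^{-1/3}$ apart, so neither exponent in (i) can be lowered. The exponent $4/3$ is that of Meshkov's elliptic theorem \cite{Me}. Landis-type questions for ancient solutions, with decay assumed on all of $\R^d$, are studied in \cite{ABG,SL}. We do not determine the best $c_0$, nor whether the exponents in (i) improve for real scalar solutions.
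\end{remark}

We return to the three problems above. The difference of two bounded solutions of $\partial_tu=\Delta u+f(u)$, with $f$ locally Lipschitz, satisfies \eqref{eq:pot}. Consider the nodes $|n|^{\alpha-1}n$, $n\in\mathbb Z^d\setminus\{0\}$. Their values at one instant therefore determine every bounded solution if $0<\alpha<\frac12$, and every bounded ancient solution if $0<\alpha<\frac34$. We also obtain the following.

\begin{corollary}\label{cor}
(i) Let $v$ be a smooth solution of the unforced Navier--Stokes equations with unit viscosity in $\R^3\times(0,T]$. Assume that $v$ and $\nabla v$ are bounded and that $v\to0$ uniformly as $|x|\to\infty$. If $\operatorname{curl}v(\cdot,T)$ vanishes on a set with $\kappa(\Lambda)<2\pi T$, then $v\equiv0$.

(ii) If $\kappa(\Lambda)<\frac12$, the functions $e^{-\pi|x-\lambda|^2}$, $\lambda\in\Lambda$, span a dense subspace of $L^p(\R^d)$ for $1\le p<\infty$. The number $\frac12$ cannot be increased.

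(iii) Assume that $\dist(x,\Lambda)=O(|x|^{-\nu})$ with $\nu>1$. For all $M,T>0$ there is $C$ such that every bounded solution of \eqref{eq:pot} in $\R^d\times(0,T]$ satisfies
\[
\|u(\cdot,T)\|_{L^\infty(\R^d)}\le C\int_0^T\sup_{\lambda\in\Lambda}|u(\lambda,t)|\,dt .
\]
\end{corollary}

\subsection*{Strategy of the proof}
We turn the zeros into Gaussian decay and then show that the decay is too fast. This two-step scheme is used in \cite{KNS} for the Fourier transform and in \cite{JPR} for Schr\"odinger equations with potentials. There the zeros enter through Poincar\'e inequalities between consecutive zeros. These have no analogue for $d\ge2$, where points have zero capacity.

Our first step is the following local statement, in which $T=1$. Fix $\kappa\in(0,2\pi)$. For $N>1$, let $\mathcal C_N$ be the class of pairs $(u,R)$ with $R\ge N$ such that, with $\Omega=\{R/N<|x|<NR\}$,
\begin{itemize}
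\item $|Pu|\le N^{-1}(|x||u|+|\nabla u|)$ and $|u|\le e^{|x|^2/N}$ in $\Omega\times(0,1]$;
\item for some set $\Lambda$, $\dist(x,\Lambda)\le\kappa/|x|$ on $\Omega$ and $|u(\lambda,1)|\le e^{-N|\lambda|^2}$ on $\Lambda\cap\Omega$.
\end{itemize}

\begin{theorem}\label{thm:shell}
For all $a>0$ and $t_1\in(0,1)$ there is $N$ such that every $(u,R)\in\mathcal C_N$ satisfies $|u(x,t)|\le e^{-aR^2}$ for $|x|=R$ and $t_1\le t\le1$.
\end{theorem}

To prove it, we study the best rate $\Gamma(t)$ in a bound of the form $|u|\lesssim e^{-\Gamma(t)|x|^2}$. A Carleman estimate gives, in the viscosity sense,
\[
\Gamma''+24\Gamma\Gamma'+64\Gamma^3\le0 .
\]
Near the final time and at the scale $1/|x|$, the weighted solution is close to a band-limited function. Beurling's sampling theorem then yields the boundary condition $4\Gamma^2+\Gamma'\ge(\pi/2\kappa)^2$ at $t=1$. Finally, we slide explicit barriers under $\Gamma$. They are the decay rates of complex heat kernels, which also appear in the parabolic Hardy theorem of \cite{EKPV16}. The boundary condition excludes a disc of radius $\kappa/2\pi$ from their parameter space, and one can pass around this disc precisely when $\kappa<2\pi$.

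Section \ref{sec:prelim} collects the tools, and Section \ref{sec:max} proves a weighted maximum principle that holds up to the final time. Theorems \ref{thm:shell} and \ref{thm:main} are proved in Section \ref{sec:finite}. Section \ref{sec:whole} contains the proofs of the remaining results.

\subsection*{Notation}
We write $\langle x\rangle=(1+|x|^2)^{1/2}$, $B_r=\{|x|<r\}$ and $Q_r=B_r\times(-r^2,0]$. The symbols $\nabla$ and $D^2$ act on the space variables. Solutions belong locally to the parabolic Sobolev space $W^{2,1}_2$, up to and including the final time. The positive constants $c,C$ may vary from one occurrence to the next, but never depend on the large parameter $R$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Parabolic estimates}
Suppose that $|PU|\le|U|+|\nabla U|$ in $Q_2$. The interior $L^p$ estimates \cite[Chapter VII]{Li} and Sobolev embedding give
\begin{equation}\label{eq:reg}
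\|U\|_{C^{1/4}(\overline{Q_1})}+\|\nabla U\|_{C^{1/4}(\overline{Q_1})}\le C\|U\|_{L^2(Q_2)} .
\end{equation}
If $u$ is a bounded solution of \eqref{eq:pot} in the whole space, iterating Duhamel's formula gives
\begin{equation}\label{eq:fwd}
|u(\cdot,t)|\le e^{M(t-s)}e^{(t-s)\Delta}|u(\cdot,s)|,\qquad s<t .
\end{equation}

\subsection{Beurling's sampling theorem}
Spectra refer to the characters $e^{ix\cdot\xi}$.

\begin{theorem}[\cite{Be}, see also \cite{OU}]\label{thm:beurling}
Let $k,\rho>0$ with $k\rho<\pi/2$, and let $\dist(x,Z)\le\rho$ for all $x\in\R^d$. A bounded continuous function with spectrum in $\overline{B_k}$ that vanishes on $Z$ is zero.
\end{theorem}

\subsection{The conjugated heat operator}
For a smooth real function $\psi$ on $\R^d\times\R$, a set $D\subset\R^d\times\R$ and $R\ge1$, put
\[
H=|\nabla\psi|^2+\partial_t\psi,\qquad \varphi(x,t)=R^2\psi(x/R,t),\qquad D_R=\{(x,t):(x/R,t)\in D\}.
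\]
If $f=e^\varphi v$, then $e^\varphi Pv=\mathcal Af-\mathcal Sf$, where
\[
\mathcal A=\partial_t+2\nabla\varphi\cdot\nabla+\Delta\varphi,\qquad \mathcal S=\Delta+R^2H .
\]
Here and in the next formula, $\psi$, $H$ and their derivatives are evaluated at $(x/R,t)$. For compactly supported $v\in W^{2,1}_2$, integrating the cross term by parts gives
\begin{equation}\label{eq:id}
\|e^\varphi Pv\|^2=\|\mathcal Af\|^2+\|\mathcal Sf\|^2+\iint 4D^2\psi(\nabla f,\nabla f)+\Big(R^2(\partial_tH+2\nabla\psi\cdot\nabla H)-R^{-2}\Delta^2\psi\Big)|f|^2 ,
\end{equation}
with norms in $L^2(dx\,dt)$. We call $\psi$ \emph{admissible} on $D$ if, for some $\mu\in\R$,
\begin{equation}\label{eq:adm}
4D^2\psi-\mu I>0\qquad\text{and}\qquad \partial_tH+2\nabla\psi\cdot\nabla H+\mu H>0\qquad\text{on }D .
\end{equation}
This is a form of H\"ormander's pseudoconvexity condition. We need the resulting Carleman estimate with an additional Hardy term in time.

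\begin{lemma}\label{lem:carl}
Let $\psi$ be admissible on a compact set $D$. For large $R$ and all $v\in W^{2,1}_2$ with compact support in $D_R\cap\{t<1\}$,
\[
\iint e^{2\varphi}\Big(R^2|v|^2+|\nabla v|^2+\frac{|v|^2}{(1-t)^2}\Big)\le C\iint e^{2\varphi}|Pv|^2 .
\]
\end{lemma}

\begin{proof}
Add $\mu\langle\mathcal Sf,f\rangle=\mu\iint(R^2H|f|^2-|\nabla f|^2)$ to both sides of \eqref{eq:id}. Since $|\mu\langle\mathcal Sf,f\rangle|\le\|\mathcal Sf\|^2+\mu^2\|f\|^2$, condition \eqref{eq:adm} gives, for large $R$,
\[
\|e^\varphi Pv\|^2\ge\|\mathcal Af\|^2+c\|\nabla f\|^2+cR^2\|f\|^2 .
\]
Next, $2f\cdot\mathcal Af=\partial_t|f|^2+2\operatorname{div}(|f|^2\nabla\varphi)$, so that
\[
2\Big\langle\mathcal Af,\frac f{1-t}\Big\rangle=-\Big\|\frac f{1-t}\Big\|^2 .
\]
Hence $\|f/(1-t)\|\le2\|\mathcal Af\|$. It remains to note that $e^\varphi|\nabla v|\le|\nabla f|+CR|f|$.
\end{proof}

One particular weight will be used twice. For a unit vector $e$, $A\ge1$ and $t_*\in\R$, let
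\begin{equation}\label{eq:lin}
\psi(x,t)=x\cdot e+A|x|^2-(t-t_*)^2 .
\end{equation}
Then $4D^2\psi=8AI$. For $|x|\le1/(8A)$ we have $\frac34\le|\nabla\psi|\le\frac54$ and
\[
\partial_tH+2\nabla\psi\cdot\nabla H=8A|\nabla\psi|^2-2\ge2A .
\]
Thus $\psi$ is admissible there with $\mu=0$. Moreover, for $v$ compactly supported in $\{|x|\le R/(8A)\}$, identity \eqref{eq:id} gives
\begin{equation}\label{eq:linC}
A\iint e^{2\varphi}\big(R^2|v|^2+|\nabla v|^2\big)\le3\iint e^{2\varphi}|Pv|^2 .
\end{equation}

\section{From zeros to a weighted maximum principle}\label{sec:max}

In this section $k,\rho>0$ are fixed, with $k\rho<\pi/2$. We begin with a Liouville theorem.

\begin{lemma}\label{lem:liou}
Let $p\in\R^d$ and $q\in\R$ satisfy $|p|^2+q\le k^2$. Let $U$ be caloric in $\R^d\times(-\infty,0]$, and assume that $F(y,s)=e^{p\cdot y+qs}U(y,s)$ has polynomial growth. If every $y\in\R^d$ is within distance $\rho$ of a zero of $U(\cdot,0)$, then $U\equiv0$.
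\end{lemma}

\begin{proof}
We have $\partial_sF=\Delta F-2p\cdot\nabla F+(|p|^2+q)F$. Put $\ell(\xi)=|p|^2+q-|\xi|^2-2ip\cdot\xi$. Taking the Fourier transform in $y$, we get
\begin{equation}\label{eq:dual}
\langle\widehat F(0),g\rangle=\langle\widehat F(s),e^{-s\ell}g\rangle,\qquad s\le0,\quad g\in C_c^\infty(\R^d).
\end{equation}
If $\supp g\subset\{|\xi|>k\}$, then $e^{-s\ell}g\to0$ exponentially fast in every Schwartz seminorm as $s\to-\infty$. Since $F$ grows polynomially, $F(\cdot,0)$ has spectrum in $\overline{B_k}$.

Choose $\varepsilon>0$ with $(k+\varepsilon)\rho<\pi/2$, and a nonzero Schwartz function $\zeta$ with spectrum in $B_\varepsilon$. By Theorem \ref{thm:beurling}, $\zeta F(\cdot,0)=0$. As $\zeta$ is analytic, $F(\cdot,0)=0$. Multiplication by $e^{-s\ell}$ is a bijection of $C_c^\infty$, so \eqref{eq:dual} gives $F\equiv0$.
\end{proof}

Compactness turns this into an inequality for approximate solutions. Let
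\[
\omega(y,s)=(1+|y|)^{-d-1}(1+|s|)^{-2}.
\]

\begin{lemma}\label{lem:layer}
Given $K,\varepsilon>0$, there is $L>4+4\rho$ with the following property. Assume that $|p|+|q|\le K$ and $|p|^2+q\le k^2$, that $|PU|\le L^{-1}(|U|+|\nabla U|)$ in $Q_L$, and that $Z\subset B_L$ satisfies $\dist(y,Z)\le\rho$ on $B_{L/2}$. Then $F=e^{p\cdot y+qs}U$ satisfies
\[
\iint_{Q_1}|F|^2\le\varepsilon\iint_{Q_L}|F|^2\omega+L\sup_{Z}|F(\cdot,0)|^2 .
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(U_n,p_n,q_n,Z_n)$ with $L=n\to\infty$, which we normalize so that
\[
\iint_{Q_1}|F_n|^2=1,\qquad\iint_{Q_n}|F_n|^2\omega\le\frac1\varepsilon,\qquad\sup_{Z_n}|F_n(\cdot,0)|^2\le\frac1n .
\]
By \eqref{eq:reg}, along a subsequence $(p_n,q_n)\to(p,q)$ and $U_n\to U$ locally uniformly in $\R^d\times(-\infty,0]$, together with the gradients. The limit is caloric and nonzero, and $\iint|F|^2\omega<\infty$. Applying \eqref{eq:reg} on translates of $Q_2$ gives $|F|^2\le C/\omega$, so $F$ has polynomial growth.

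Given $y$, choose $z_n\in Z_n$ with $|z_n-y|\le\rho+1/n$. Any limit point of $(z_n)$ is a zero of $U(\cdot,0)$ within distance $\rho$ of $y$. This contradicts Lemma \ref{lem:liou}.
\end{proof}

The main result of this section says that, at the final time, only the values on $\Lambda$ are needed as boundary data.

\begin{proposition}\label{prop:max}
Let $\psi$ be admissible on a compact set $D$, with $H\le k^2$ on $D\cap\{t=1\}$, and let $D'$ be a compact subset of the interior of $D$. There is $C_0$ such that the following holds for $R\ge C_0$. Assume that
\[
|Pu|\le C_0^{-1}(R|u|+|\nabla u|)\ \text{ on }D_R\cap\{t\le1\},\qquad \dist(x,\Lambda)\le\rho/R\ \text{ whenever }(x,1)\in D_R .
\]
Put $w=e^\varphi|u|$ for $t\le1$ and $w=0$ for $t>1$. Let $S$ be the supremum of $w$ over the union of $(D\setminus D')_R$ and $D_R\cap(\Lambda\times\{1\})$. Then
\[
\sup_{D'_R}w\le R^{C_0}S .
\]
\end{proposition}

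If $D\subset\{t<1\}$, the assumptions on $H$ and $\Lambda$ are empty.

\begin{proof}
Fix a smooth $0\le\chi\le1$, compactly supported in the interior of $D$ and equal to $1$ near $D'$. Put $\chi_R=\chi(x/R,t)$ and
\[
I=\iint_{t<1}\frac{\chi_R^2w^2}{(R^{-2}+1-t)^2},\qquad J=R^4\iint_{1-R^{-2}<t<1}\chi_R^2w^2 .
\]
Both quantities are finite. We bound each in terms of the other.

\emph{Step 1: the Carleman estimate.} Let $\beta$ be smooth, with $\beta=0$ on $(-\infty,\frac12]$ and $\beta=1$ on $[1,\infty)$. We apply Lemma \ref{lem:carl} to $v=\beta(R^2(1-t))\chi_Ru$. There are three contributions to $Pv$.

The first is at most $C_0^{-1}(R|v|+|\nabla v|)$, and is absorbed if $C_0$ is large. The second comes from the derivative of $\beta$ and contributes at most $CJ$. The third is at most $C(|u|+|\nabla u|)$, and is supported where a derivative of $\chi_R$ is nonzero. Since $\varphi$ has bounded oscillation on translates of $Q_{2/R}$ inside $D_R$, the rescaled estimate \eqref{eq:reg} gives $e^\varphi(|u|+|\nabla u|)\le CRS$ there. Finally, the layer $1-R^{-2}<t<1$ contributes at most $J$ to $I$. Therefore
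\begin{equation}\label{eq:IJ}
I\le C_1J+R^CS^2 .
\end{equation}

\emph{Step 2: the last time layer.} Let $\varepsilon>0$, and take $L$ from Lemma \ref{lem:layer} with $K=1+\sup_D(|\nabla\psi|+|\partial_t\psi|)$. Fix a compact neighbourhood $D''$ of $\supp\chi$ in the interior of $D$. For $(x_0,1)\in D''_R$, set
\[
U(y,s)=u(x_0+y/R,\,1+s/R^2),\qquad(p,q)=(\nabla\psi,\partial_t\psi)(x_0/R,1).
\]
Let $R$ be large in terms of $L$. Then the points $(x_0+y/R,1+s/R^2)$ with $(y,s)\in Q_L$ lie in $D_R$, and at these points $\varphi$ differs from $\varphi(x_0,1)+p\cdot y+qs$ by at most $1$. Moreover, Lemma \ref{lem:layer} applies with $Z=R(\Lambda-x_0)\cap B_L$. Writing $W(y,s)=w(x_0+y/R,1+s/R^2)$, we obtain
\[
\iint_{Q_1}W^2\le e^4\varepsilon\iint_{Q_L}W^2\omega+e^4LS^2 .
\]
We integrate over $x_0$ and multiply by $R^2$. By Fubini's theorem, the left-hand side becomes at least $|B_1|J$. Since $(1+|y|)^{-d-1}$ is integrable,
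\[
J\le C_2\,\varepsilon\iint_{D_R\cap\{t<1\}}\frac{w^2}{(R^{-2}+1-t)^2}+CLR^{d+2}S^2,
\]
where $C_2$ depends only on $d$. On the part of $D_R$ where $\chi_R\ne1$ we have $w\le S$. Hence
\[
J\le C_2\,\varepsilon I+R^CS^2 .
\]

Choosing $\varepsilon=1/(2C_1C_2)$, we deduce from \eqref{eq:IJ} that $I\le R^CS^2$. As $D$ is bounded, $\iint\chi_R^2w^2\le R^CS^2$. One more application of \eqref{eq:reg} at the scale $1/R$ gives the bound on $D'_R$.
\end{proof}

\section{Proof of the uniqueness result on a finite time interval}\label{sec:finite}

We first prove Theorem \ref{thm:shell} and then deduce Theorem \ref{thm:main}. Fix $\kappa\in(0,2\pi)$. The classes $\mathcal C_N$ are invariant under rotations. Also, if $1/N<\eta\le1$, then
\begin{equation}\label{eq:nest}
(u,R)\in\mathcal C_N,\quad\eta R\le R'\le R/\eta\quad\Longrightarrow\quad(u,R')\in\mathcal C_{\eta N}.
\end{equation}
For $t\in(0,1]$, define
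\[
\Gamma_N(t)=\inf\big\{-R^{-2}\log|u(x,t)|:(u,R)\in\mathcal C_N,\ |x|=R\big\},\qquad\Gamma(t)=\liminf_{N\to\infty,\ s\to t}\Gamma_N(s),
\]
where $s\in(0,1]$ is allowed to equal $t$. This is a relaxed limit in the sense of Barles and Perthame \cite{BP}. The function $\Gamma:(0,1]\to[0,\infty]$ is lower semicontinuous. By compactness of $[t_1,1]$, Theorem \ref{thm:shell} follows once we show that $\Gamma\equiv\infty$.

\subsection{A differential inequality for the decay rate}

\begin{lemma}\label{lem:visc}
Let $t_0\in(0,1]$, and let $\gamma$ be smooth, with $\gamma\le\Gamma$ in a neighbourhood of $t_0$ in $(0,1]$. Assume that
\begin{equation}\label{eq:ode}
\gamma''+24\gamma\gamma'+64\gamma^3>0\quad\text{at }t_0 .
\end{equation}
If $t_0=1$, assume also that
\begin{equation}\label{eq:bc}
4\gamma(1)^2+\gamma'(1)<\Big(\frac\pi{2\kappa}\Big)^2 .
\end{equation}
Then $\gamma(t_0)<\Gamma(t_0)$.
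\end{lemma}

\begin{proof}
Suppose that $\gamma(t_0)=\Gamma(t_0)$. After rotations, we find $N_n\to\infty$, $t_n\to t_0$ and $(u_n,R_n)\in\mathcal C_{N_n}$, with associated sets $\Lambda_n$, such that
\begin{equation}\label{eq:touch}
-R_n^{-2}\log|u_n(R_ne_1,t_n)|\to\gamma(t_0).
\end{equation}
Let
\[
\psi(x,t)=\gamma(t)|x|^2-|x-e_1|^4-(t-t_0)^4 .
\]
The quartic terms do not affect $H$ or \eqref{eq:adm} at $(e_1,t_0)$. At this point,
\[
H=4\gamma^2+\gamma',\qquad4D^2\psi=8\gamma I,\qquad\partial_tH+2\nabla\psi\cdot\nabla H+8\gamma H=\gamma''+24\gamma\gamma'+64\gamma^3 .
\]
Taking $\mu$ slightly below $8\gamma(t_0)$, we see that $\psi$ is admissible on a closed ball $D$ with centre $(e_1,t_0)$ and small radius $r<\min\{\frac12,t_0\}$. If $t_0<1$, we arrange that $D\subset\{t<1\}$. If $t_0=1$, condition \eqref{eq:bc} lets us choose $r$ and $k$ so that $H\le k^2$ on $D$ and $k\rho<\pi/2$, where $\rho=\kappa/(1-r)$. Let $D'$ be the concentric closed ball of radius $r/2$. For large $n$, Proposition \ref{prop:max} applies to $u_n$ with $R=R_n$. Call the weighted function $w_n$.

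By \eqref{eq:nest}, for $(\xi,s)\in D$ with $s\le1$ we have
\[
R_n^{-2}\log|u_n(R_n\xi,s)|\le-\Gamma_{N_n/2}(s)|\xi|^2 .
\]
The definition of $\Gamma$, the inequality $\gamma\le\Gamma$ and compactness give $\Gamma_{N_n/2}(s)\ge\gamma(s)-o(1)$, uniformly in these $s$. Consequently
\[
\limsup_{n\to\infty}R_n^{-2}\log\sup_{(D\setminus D')_{R_n}}w_n\le-\frac{r^4}{32}.
\]
On $D_{R_n}\cap(\Lambda_n\times\{1\})$ we have $R_n^{-2}\log w_n\le C-N_n/4\to-\infty$. On the other hand, $R_n^{-2}\log w_n(R_ne_1,t_n)\to0$ by \eqref{eq:touch}. This contradicts Proposition \ref{prop:max}.
\end{proof}

\subsection{Sliding the barriers}
For $r\in\R$ and $\sigma>0$, put
\[
\gamma_{r,\sigma}(t)=\frac{t-r}{4((t-r)^2+\sigma^2)},\qquad\text{so that}\qquad4\gamma_{r,\sigma}^2+\gamma_{r,\sigma}'=\frac{\sigma^2}{4((t-r)^2+\sigma^2)^2}.
\]
Let $h=\kappa/2\pi<1$. Then $\gamma_{r,\sigma}$ satisfies \eqref{eq:bc} exactly when $(r,\sigma)$ belongs to
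\[
\mathcal G=\{(r,\sigma):\sigma>0,\ (1-r)^2+(\sigma-h)^2>h^2\}.
\]

\begin{lemma}\label{lem:slide}
Let $t_0\in(0,1)$, and consider a compact path in $\mathcal G$ along which $\gamma_{r,\sigma}(t_0)<\Gamma(t_0)$. If $\gamma_{r,\sigma}<\Gamma$ on $[t_0,1]$ at the start of the path, then $\gamma_{r,\sigma}\le\Gamma$ on $[t_0,1]$ at its end.
\end{lemma}

\begin{proof}
We may assume that $\Gamma\not\equiv\infty$ on $[t_0,1]$. For small $\varepsilon>0$, let
\[
y(t)=(t-r)^2+\sigma^2+\varepsilon(t-1)^3,\qquad\gamma=\frac{y'}{8y}.
\]
As $\varepsilon\to0$, we have $\gamma\to\gamma_{r,\sigma}$ uniformly on $[t_0,1]$ and along the path. By lower semicontinuity and compactness, the two strict inequalities in the hypothesis persist for $\gamma$. A direct computation gives
\[
\gamma''+24\gamma\gamma'+64\gamma^3=\frac{y'''}{8y}>0 .
\]
Condition \eqref{eq:bc} still holds, since $y(1)$, $y'(1)$ and $y''(1)$ do not depend on $\varepsilon$.

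The number $\min_{[t_0,1]}(\Gamma-\gamma)$ varies continuously along the path and is positive at the start. If it vanished, the minimum would be attained in $(t_0,1]$, contradicting Lemma \ref{lem:visc}. It is therefore positive at the end, and we let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shell}]
Let $0<t_0<r<1-h$ and $0<\sigma<2$. Consider the path that goes horizontally from $(2,2)$ to $(r,2)$, and then vertically to $(r,\sigma)$. It lies in $\mathcal G$. All the barriers along it are negative at $t_0$, and the first is negative on $[t_0,1]$. Since $\Gamma\ge0$, Lemma \ref{lem:slide} applies. Letting $\sigma\to0$, we get
\begin{equation}\label{eq:first}
\Gamma(t)\ge\frac1{4(t-r)}\qquad\text{for }0<r<1-h,\quad r<t\le1 .
\end{equation}
Letting $r\uparrow t$ shows that $\Gamma=\infty$ on $(0,1-h]$.

Now fix $t_0\in(0,1-h)$, and let $t_0<r<t\le1$. For small $\sigma$, the segment from $(t_0,\sigma)$ to $(r,\sigma)$ lies in $\mathcal G$. We have $\Gamma(t_0)=\infty$, and \eqref{eq:first} gives $\gamma_{t_0,\sigma}<\Gamma$ on $(t_0,1]$. By Lemma \ref{lem:slide}, $\Gamma(t)\ge\gamma_{r,\sigma}(t)$. Letting $\sigma\to0$ and then $r\uparrow t$, we conclude that $\Gamma(t)=\infty$.
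\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $u$ by $u(\sqrt Tx,Tt)$ and $\Lambda$ by $\Lambda/\sqrt T$, we may assume that $T=1$ and $\kappa(\Lambda)<\kappa<2\pi$. For each $N$, we have $(u,R)\in\mathcal C_N$ for all large $R$. By Theorem \ref{thm:shell}, and by \eqref{eq:reg} at the scale $1/|x|$, both $u$ and $\nabla u$ decay faster than every Gaussian, locally uniformly in $t\in(0,1]$.

Fix $t_*\in(0,1)$, a unit vector $e$, radii $R_0<R_1<R_2$, and $\tau>0$ with $[t_*-2\tau,t_*+2\tau]\subset(0,1)$. Let $B=\sup b$ and $A=1+12B^2$. Choose $\delta>0$ with $2\delta\le1/(8A)$ and $2\delta+4A\delta^2\le\tau^2/2$. The weight \eqref{eq:lin} gives
\[
\varphi=R\,x\cdot e+A|x|^2-R^2(t-t_*)^2 .
\]
Let $\chi$ be a cutoff whose derivatives are bounded uniformly in $R$, such that
\[
\chi=1\ \text{ on }\{R_2\le|x|\le\delta R,\ |t-t_*|\le\tau\},\qquad\supp\chi\subset\{R_1\le|x|\le2\delta R,\ |t-t_*|\le2\tau\}.
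\]
For large $R$, the function $v=\chi u$ satisfies
\[
|Pv|^2\le4B^2(R^2|v|^2+|\nabla v|^2)+C(|u|^2+|\nabla u|^2)\mathbf 1_{\supp\chi\cap\{\chi\ne1\}} .
\]
We insert this in \eqref{eq:linC} and absorb the first term. The second term is supported in three regions. Where $|x|\le R_2$, we have $\varphi\le RR_2+C$. Where $|t-t_*|\ge\tau$, we have $\varphi\le-\tau^2R^2/2$. Where $|x|\ge\delta R$, we have $\varphi\le R^2$, which is outweighed by the decay of $u$ and $\nabla u$. Hence
\[
\iint e^{2\varphi}|v|^2\le Ce^{2RR_2}.
\]

Suppose that $u(x_0,t_*)\ne0$ and $x_0\cdot e>R_2$. Integrating over a small ball around $x_0$ and over $|t-t_*|\le1/R$, we bound the left-hand side from below by $cR^{-1}e^{2R(R_2+c)}$. This is impossible for large $R$. Since $e$, $R_2>R_0$ and $t_*$ are arbitrary, $u\equiv0$.
\end{proof}

\section{Proof of the results in the whole space}\label{sec:whole}

Theorems \ref{thm:stab} and \ref{thm:anc}(i) both follow from one estimate, which carries the smallness in Theorem \ref{thm:shell} to the centre of the shell.

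\subsection{Smallness on a ball}

\begin{proposition}\label{prop:ball}
Let $0<\kappa<2\pi$. There are $N\ge2$ and $c_1\in(0,1)$, depending only on $d,m,\kappa$, such that the following holds for $R\ge N$. Let $\Omega=\{R/N<|x|<NR\}$. Assume that $|u|\le1$ and $|Pu|\le N^{-2}R|u|$ in $\R^d\times(0,1]$, and that
\[
\dist(x,\Lambda)\le\kappa/|x|\ \text{ on }\Omega,\qquad|u(\cdot,1)|\le e^{-N^3R^2}\ \text{ on }\Lambda\cap\Omega .
\]
Then $|u(x,t)|\le e^{-c_1R^2}$ for $|x|\le c_1R$ and $\frac12\le t\le1$.
\end{proposition}

\begin{proof}
The hypotheses imply that $(u,R)\in\mathcal C_N$. Let $\delta=1/400$. If $N$ is large, \eqref{eq:nest} and Theorem \ref{thm:shell} give
\[
|u|\le e^{-R^2}\qquad\text{for }\delta R\le|x|\le2\delta R,\quad\tfrac14\le t\le1 .
\]
We apply Proposition \ref{prop:max} with the weight \eqref{eq:lin}, taking $A=1$, $t_*=\frac12$ and
\[
D=\{|x|\le2\delta,\ |t-\tfrac12|\le\tfrac14\},\qquad D'=\{|x|\le\delta,\ |t-\tfrac12|\le\tfrac18\}.
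\]
On $D$ we have $\psi\le\frac1{128}-(t-\frac12)^2$, so that $S\le e^{-R^2/128}$. Since $\psi(x,\frac12)\ge-\delta$ for $|x|\le\delta$, we obtain, for $N$ large,
\[
|u(x,\tfrac12)|\le e^{-\delta R^2}\qquad\text{for }|x|\le\delta R .
\]
For $|x|\le\delta R/2$ and $\frac12\le t\le1$, estimate \eqref{eq:fwd} and the Gaussian tail bound now give $|u(x,t)|\le e^R(e^{-\delta R^2}+Ce^{-cR^2})$. The claim follows.
\end{proof}

\subsection{Stability and its consequences}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
We may take $T=1$ and $\sup|u|=1$. Choose $0<\kappa'<\kappa<2\pi$ and $R_\Lambda$ so that $\dist(x,\Lambda)\le\kappa'/|x|$ for $|x|\ge R_\Lambda$. Take $N,c_1$ from Proposition \ref{prop:ball}. By Theorem \ref{thm:main}, the number $\varepsilon=\sup_\Lambda|u(\cdot,1)|$ is positive. Define $R$, $\eta$ and $R'$ by
\[
\varepsilon=e^{-N^3R^2},\qquad\eta=\frac{1-\kappa'/\kappa}N,\qquad R'=\frac{\eta R}{2N}.
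\]
Assume first that $R\ge R_*=C(1+M+R_\Lambda)$, where $C=C(d,m,\kappa,\kappa')$ is large. Fix $x_0\in\R^d$.

If $|x_0|\le\eta R$, then $|x+x_0|\ge(\kappa'/\kappa)|x|$ for $|x|\ge R/N$. Proposition \ref{prop:ball} then applies to $u(\cdot+x_0,\cdot)$ and $\Lambda-x_0$, with radius $R$. If $|x_0|>\eta R$, then $|x+x_0|\ge\eta R/2\ge|x|$ for $|x|\le NR'$, and the proposition applies with radius $R'$. In both cases,
\[
|u(x_0,1)|\le e^{-c_1R'^2}=\varepsilon^\theta,\qquad\theta=\frac{c_1\eta^2}{4N^5}.
\]
If instead $R<R_*$, then $1\le e^{N^3R_*^2}\varepsilon^\theta$. The theorem follows, with the constant
\begin{equation}\label{eq:const}
\exp\big(C(1+M+R_\Lambda)^2\big),
\end{equation}
where $C$ and $\theta$ depend only on $d,m,\kappa,\kappa'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) The vorticity $u=\operatorname{curl}v$ is bounded and satisfies $|Pu|\le|\nabla v||u|+|v||\nabla u|$, which is of the form \eqref{eq:gen}. By Theorem \ref{thm:main}, $u\equiv0$. Then $v$ is harmonic and tends to zero, so $v\equiv0$.

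(ii) Let $T=1/(4\pi)$, and let $f\in L^{p'}$ annihilate the translates. Then $u=e^{t\Delta}f$ vanishes on $\Lambda\times\{T\}$ and is bounded for $t\ge\varepsilon>0$. Theorem \ref{thm:main} applies on $(\varepsilon,T]$ for all small $\varepsilon$, so $f=0$. Conversely, take the function of Remark \ref{rem:sharp} with $T+\varepsilon$ in place of $T$. Its value at time $\varepsilon$ is a nonzero Schwartz function that annihilates the translates along a set with $\kappa(\Lambda)=\frac12+2\pi\varepsilon$.

(iii) Let $n(t)=\|u(\cdot,t)\|_\infty$, $g(t)=\sup_\Lambda|u(\cdot,t)|$ and $\beta=(\nu+1)/(\nu-1)$. For $0<\tau\le T$, the set $\Lambda/\sqrt\tau$ satisfies $\dist(x,\Lambda/\sqrt\tau)\le1/|x|$ when $|x|\ge C\tau^{-\beta/2}$. We rescale, and use \eqref{eq:fwd} and \eqref{eq:const} with $\kappa'=1$ and $\kappa=2$. This gives
\[
n(t)\le e^{C(t-s)^{-\beta}}g(t)^\theta n(s)^{1-\theta},\qquad0<s<t\le T .
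\]
We iterate along a geometric sequence of times, as in \cite{PW}. Let $G>\int_0^Tg$ and $t_j=Tq^j$, where $0<q<1$ and $q^\beta>1-\theta$. The upper half of $(t_{j+1},t_j)$ contains a time $t$ with $g(t)\le2G/(t_j-t_{j+1})$. Since $n(t_j)\le e^{MT}n(t)$,
\[
n(t_j)\le e^{Cq^{-j\beta}}G^\theta n(t_{j+1})^{1-\theta}.
\]
As $n$ is bounded, iteration gives $n(T)\le G\exp\big(C\sum_j(1-\theta)^jq^{-j\beta}\big)$, and the series converges.
\end{proof}

\subsection{Ancient solutions}

\begin{proof}[Proof of Theorem \ref{thm:anc}(i)]
By scaling, we may assume that $M=1$ and $|u|\le1$. Take $N,c_1$ from Proposition \ref{prop:ball} with $\kappa=1$, and put $c_0=N^{-8}$. For large $T$, let
\[
v(x,t)=u(\sqrt Tx,T(t-1)),\qquad R=N^2T .
\]
Then $|Pv|\le N^{-2}R|v|$. If $R/N<|x|<NR$, the point $X=\sqrt Tx$ satisfies $NT^{3/2}<|X|<N^3T^{3/2}$. Therefore
\[
|x|\dist(x,\Lambda/\sqrt T)=\frac{|X|\dist(X,\Lambda)}T\le\frac{c_0|X|^{2/3}}T\le c_0N^2\le1 .
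\]
If moreover $X\in\Lambda$, then
\[
|v(x,1)|\le Ce^{-N^8T^2}=Ce^{-N^4R^2}\le e^{-N^3R^2}.
\]
Proposition \ref{prop:ball} gives $|u(X,t)|\le e^{-c_1R^2}$ for $|X|\le c_1R\sqrt T$ and $-T/2\le t\le0$. We conclude by letting $T\to\infty$.
\end{proof}

\subsection{Optimality of the exponents}
As in Meshkov's construction \cite{Me}, the solution passes from one mode to the next as $|x|$ grows. Our modes are thermal waves of increasing time frequency, all with the same zeros at $t=0$.

\begin{proof}[Proof of Theorem \ref{thm:anc}(ii)]
For $r=|x|>1$ and $j\in\mathbb Z$, put
\[
k=r^{1/3},\qquad\Phi=\tfrac34r^{4/3},\qquad E=e^{-\Phi},\qquad\alpha_j=\Phi-jt .
\]
Since $|\nabla\Phi|=k$,
\begin{equation}\label{eq:wave}
P(E\sin\alpha_j)=(2k^2-j)E\cos\alpha_j+(\Delta\Phi)E(\sin\alpha_j-\cos\alpha_j),\qquad\Delta\Phi=O(k^{-2}).
\end{equation}
Take $\chi\in C_c^\infty((-1,1))$ with $\chi=1$ on $[-\frac34,\frac34]$, and $\zeta\in C_c^\infty((-\frac34,\frac34))$ with $\sum_j\zeta(\cdot-j)=1$, both real. Write $\chi_j=\chi(2k^2-j)$ and $\zeta_j=\zeta(2k^2-j)$, and define
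\[
v=\sum_{j\text{ even}}\chi_jE\sin\alpha_j+i\sum_{j\text{ odd}}\chi_jE\sin\alpha_j .
\]
Within each sum the supports are disjoint, so
\begin{equation}\label{eq:low}
|v|\ge E|\sin\alpha_j|\qquad\text{on }\supp\zeta_j .
\end{equation}

We have $\partial_r(2k^2)=4/(3k)$. Together with \eqref{eq:wave}, this shows that $Pv=Eg$, where $g$ is a sum of terms $a(r)\sin\alpha_j$ and $a(r)\cos\alpha_j$ supported in $\{|2k^2-j|<1\}$, with $a,a',a''$ uniformly bounded. Hence $G_j=\zeta_jEg/(2k^2)$ satisfies
\[
k^2|G_j|+k|\nabla G_j|+|PG_j|\le CE .
\]
We use these functions to cancel the error where $v$ is small. On $\supp\zeta_j$ we have $j=O(k^2)$, and so
\begin{align*}
P(G_j\sin^2\alpha_j)&=(PG_j)\sin^2\alpha_j-\big((j+\Delta\Phi)G_j+2\nabla G_j\cdot\nabla\Phi\big)\sin2\alpha_j-2k^2G_j\cos2\alpha_j\\
&=-\zeta_jEg+O(E|\sin\alpha_j|).
\end{align*}
Set $u=v+\sum_jG_j\sin^2\alpha_j$. By \eqref{eq:low}, $|Pu|\le C|v|$ and $|u-v|\le Ck^{-2}|v|$. For some $r_0$ and all $r\ge r_0$, we thus have
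\[
\tfrac12|v|\le|u|\le CE,\qquad|Pu|\le C|u| .
\]
The function $u$ is radial and $2\pi$-periodic in $t$, and $u(\cdot,0)=0$ where $\Phi\in\pi\mathbb Z$.

It remains to fill in a ball. Choose $r_1>r_0$ such that $\Phi(r_1)\notin\pi\mathbb Z$ and $2k(r_1)^2\in(j+\frac14,j+\frac34)$ for some $j$. There $\chi_j=\chi_{j+1}=1$. If $\sin\alpha_j=\sin\alpha_{j+1}=0$, then $t\in\pi\mathbb Z$ and hence $\Phi\in\pi\mathbb Z$. So $v$, and with it $u$, has no zeros for $r_1-\varepsilon\le r\le r_1$, if $\varepsilon$ is small.

Let $\varrho$ be smooth and constant near $0$, with $\varrho(r)=r$ for $r\ge r_1$ and $\varrho([0,r_1])\subset[r_1-\varepsilon,r_1]$. The function $u(\varrho(|x|),t)$ is smooth on $\R^d\times\R$ and periodic in time. It has no zeros for $|x|\le r_1$, so it satisfies \eqref{eq:pot} there by compactness. For $|x|\ge r_1$ it coincides with $u$, and it therefore has all the required properties.
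\end{proof}

\end{document}
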